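# Chaos Down to Onset in Large Aspect Ratio Rayleigh-Bénard Convection Between Rigid Plates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Boussinesq equations for a layer between rigid isothermal plates have chaotic solutions in every sufficiently wide rectangular cell with periodic or slip sidewalls. This holds for every finite Prandtl number, and for all but countably many Rayleigh numbers between onset and about six times onset. The chaotic sets are saddles, and they arise from non-reciprocal coupling of rolls by the mean flow. We also prove that near onset no sustained flow has a correlation length below a constant times $\epsilon^{-1/2}$, and that chaotic solutions attain this exponent.

PACS No. 47.20.Bp

---

A fluid layer between rigid plates begins to convect when the Rayleigh number $R$ exceeds $R_c\simeq1708$. Above this value straight rolls are stable throughout the Busse balloon [1]. Morris, Bodenschatz, Cannell and Ahlers [2] nevertheless found spiral defect chaos in a wide cell at Prandtl number $\sigma\approx1$ and $\epsilon\equiv R/R_c-1\gtrsim0.4$. They measured a correlation length $\xi\propto\epsilon^{-0.43\pm0.05}$, and suggested that the chaos belongs to the wide layer and not to its sidewalls. Later work reproduced the state numerically [3], and demonstrated its coexistence with rolls [4] and its extensivity [5]. All of this evidence is experimental or numerical. Chaos has been proved for Boussinesq equations with specially constructed inhomogeneous forcing [6] and, with computer assistance, for Kolmogorov flow [7]. We know of no proof for a uniformly heated layer between rigid plates in the range of these experiments.

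In this Letter we give such a proof, and show that it extends down to onset. By a *cell* we mean a rectangular layer of unit depth which is laterally periodic, or has impermeable, stress-free, insulating sidewalls. By a *horseshoe* we mean a compact invariant set of smooth solutions, defined for all time, with a return map conjugate to the full shift on two symbols. We put $R_*=108\pi^4$, which corresponds to $\epsilon\simeq5.16$.

**Theorem 1.** *Fix $0<\sigma<\infty$. For every $R\in(R_c,R_*)$ outside a countable set there is a $\Gamma_0$ such that every cell with both sides longer than $\Gamma_0$ contains a horseshoe. Its topological entropy has a positive lower bound independent of the cell.*

All solutions decay for $R<R_c$. In the limit of large aspect ratio, the threshold for the existence of chaos is therefore exactly $R_c$.

Mean flows [8] are known to be essential to spiral defect chaos [9], and they also drive our construction. They couple rolls of different wavenumber non-reciprocally, a mechanism studied by Busse and co-workers in mode equations for stress-free plates [10]. We choose the cell so that many modes on the two neutral circles are marginal at once. (For two critical circles in other systems, see Ref. [11].) We then tune their amplitude equations to a triple zero eigenvalue, a known route to chaos [12]. The only computer-assisted input is a published theorem about a third-order ordinary differential equation [13].

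The velocity $\mathbf u$, with vertical component $w$, and the scaled temperature deviation $\theta$ obey

$$
\sigma^{-1}(\partial_t+\mathbf u\cdot\nabla)\mathbf u=-\nabla p+\nabla^2\mathbf u+\sqrt R\,\theta\hat{\mathbf z},\qquad
(\partial_t+\mathbf u\cdot\nabla)\theta=\nabla^2\theta+\sqrt R\,w ,\tag{1}
$$

with $\nabla\cdot\mathbf u=0$, and $\mathbf u=\theta=0$ at $z=0,1$. For $U=(\mathbf u,\theta)$ we write this as $\dot U=\mathcal LU-\frac12N(U,U)$, where $N(U_1,U_2)$ is the solenoidal projection of $\mathbf u_1\cdot\nabla U_2+\mathbf u_2\cdot\nabla U_1$. Let a bar denote the volume average. Then $\mathcal L$ is self-adjoint for $\langle U,U\rangle=\overline{\sigma^{-1}|\mathbf u|^2+|\theta|^2}$, and

$$
-\langle\mathcal LU,U\rangle=\mathcal D-2\sqrt R\;\overline{w\theta},\qquad \mathcal D=\overline{|\nabla\mathbf u|^2+|\nabla\theta|^2}.\tag{2}
$$

We call a field *even* if $w$ and $\theta$ are even about the midplane and the horizontal velocity is odd, and *odd* in the opposite case. The operator $\mathcal L$ preserves parity. The field $N$ is odd when its arguments have equal parity, and even otherwise.

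We first collect what is needed from linear theory. At horizontal wavenumber $k$, expansion in $\sqrt2\sin n\pi z$ gives
$$
\mathcal D\ge2\sum_n[(n^2\pi^2+k^2)^3/k^2]^{1/2}\,|w_n\theta_n|.
$$
The bracket is at least $R_*$ for $n\ge2$, and also for $n=1$ when $k$ is small or large. So for $R<R_*$ the spectrum is negative and bounded away from zero, apart from one simple even eigenvalue $\lambda(k)$ in a bounded band of $k$. Its normalized eigenfunction is

$$
\Psi_{\mathbf k}=(i\mathbf k\psi',\,k^2\psi,\,\Theta)\,e^{i\mathbf k\cdot\mathbf x},
$$

with $\psi(z)$ and $\Theta(z)$ real, and analytic in $k$ and $R$. When $\lambda=0$ they solve, with $Q=k^2$,

$$
(\partial_z^2-Q)^2\psi=\sqrt R\,\Theta,\qquad(\partial_z^2-Q)\Theta=-\sqrt R\,Q\psi,\qquad\psi=\psi'=\Theta=0\ \text{ at } z=0,1.\tag{3}
$$

Following Jeffreys [14], we write $\psi=\sum\psi_n\sin n\pi z$ over odd $n$. With $\mu=k^2/\pi^2$,
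$$
p_n\psi_n=-\frac{4\psi''(0)}{n\pi^3},\qquad p_n=\frac1{n^2}\Big[(n^2+\mu)^2-\frac{R\mu}{\pi^4(n^2+\mu)}\Big].
$$
Since $p_n>0$ for $n\ge3$, the condition $\psi'(0)=0$ requires $\psi''(0)\ne0$ and $\sum1/p_n=0$. It also follows that $\int_0^1\Theta\,dz\propto\sum[n^2(n^2+\mu)p_n]^{-1}$ is nonzero, because the only negative term has the largest weight.

The neutral curve is thus $\Phi\equiv p_1+(\sum_{n\ge3}1/p_n)^{-1}=0$. For $n\ge3$ we have $0<\partial_\mu p_n\le2(n^2+\mu)/n^2$, $\partial^2_\mu p_n>0$ and $p_n\ge\frac{65}{81}(n^2+\mu)^2/n^2$. Hence
$$
\partial_\mu^2\Phi\ge2-2\sup_{n\ge3}(\partial_\mu p_n)^2/p_n\ge2-\tfrac{72}{65}>0 .
$$
Moreover $\Phi$ decreases with $R$, and is positive for small and large $\mu$. The neutral curve therefore has one nondegenerate minimum $(k_c,R_c)$, and each $R\in(R_c,R_*)$ has exactly two neutral wavenumbers $k_-<k_+$. Since $\partial_R\lambda>0$ there by Eq. (2), $\lambda'(k_\pm)\ne0$. Near onset, $R$ and $k_\pm$ are analytic in $\delta=k_+-k_-$, and $\delta\sim\text{const}\cdot\epsilon^{1/2}$.

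To cubic order, nearly neutral modes with amplitudes $A_{\mathbf k}$ obey [15]

$$
\dot A_{\mathbf k}=\lambda A_{\mathbf k}-\frac12\sum_{\mathbf k_1+\mathbf k_2+\mathbf k_3=\mathbf k}\Lambda(\mathbf k_1|\mathbf k_2,\mathbf k_3)A_{\mathbf k_1}A_{\mathbf k_2}A_{\mathbf k_3},\tag{4}
$$

where $\Lambda=\langle N(\Psi_{\mathbf k_1},\mathcal L^{-1}N(\Psi_{\mathbf k_2},\Psi_{\mathbf k_3})),\Psi_{\mathbf k}\rangle$ is real. We justify this reduction below. The inverse exists because it acts on odd fields.

The coefficient $\Lambda$ is continuous even as $\mathbf q=\mathbf k_2+\mathbf k_3\to0$. In that limit the horizontal forcing vanishes, and incompressibility gives $\|w\|\le|\mathbf q|\|\mathbf u\|$. The induced velocity therefore tends to zero, and only the mean temperature correction remains.

The cross coupling of neutral rolls with $|\mathbf k|=k_s$ and $|\mathbf k'|=k_{s'}$ $(s,s'=\pm)$, at angle $\varphi$, is
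$$
K_{ss'}(\varphi)=\Lambda(\mathbf k|\mathbf k',-\mathbf k')+\Lambda(\mathbf k'|\mathbf k,-\mathbf k')+\Lambda(-\mathbf k'|\mathbf k,\mathbf k').
$$
The self coupling is $g_s=\frac12K_{ss}(0)$, and it is positive. Indeed, for $V=\Psi_{\mathbf k}+\Psi_{-\mathbf k}$ and $W=\frac12\mathcal L^{-1}N(V,V)\neq0$, integration by parts gives $2g_s=\langle N(V,W),V\rangle=-\langle\mathcal LW,W\rangle$. We write $K_0$ and $g_0>0$ for the values at onset.

**Lemma 1.** *The $K_{ss'}$ are even meromorphic functions of $\varphi$ with no real poles. For each $R$, the functions $K_{+-}$ and $K_{-+}$ share a simple pole. The function $D=\lim_{\delta\to0}(K_{+-}-K_{-+})/\delta$ satisfies $K_0D''-DK_0''\not\equiv0$.*

*Proof.* Let $E(Q)=\Lambda(-\mathbf k_2|\mathbf k_1,\mathbf k_2)$, with $\mathbf q=\mathbf k_1+\mathbf k_2$ and $Q=|\mathbf q|^2$. The cross coupling is a constant plus $E(Q_+)+E(Q_-)$, where $Q_\pm=k_1^2+k_2^2\pm2k_1k_2\cos\varphi$. The response at $\mathbf q$ has a poloidal part, and a mean flow along $\mathbf n=\hat{\mathbf z}\times\mathbf q$.

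The poloidal part solves Eq. (3) with odd forcing terms that are polynomial in $Q$ and $1/Q$. It is therefore meromorphic in $Q$. It is regular at $Q=-n^2\pi^2$ for large odd $n$. To see this, note that the Dirichlet operator $\mathcal O=\partial_z^2+n^2\pi^2$ on odd functions has $\|\mathcal O^{-1}\|\le[(2n-1)\pi^2]^{-1}$. A homogeneous solution then obeys
$$
\|\mathcal O\psi\|^2=Rn^2\pi^2\!\int\psi\,\mathcal O^{-1}\psi\,dz\le Rn^2\pi^2[(2n-1)\pi^2]^{-3}\|\mathcal O\psi\|^2,
$$
so it vanishes.

Put $\chi=\mathbf n\cdot\mathbf k_2=-\mathbf n\cdot\mathbf k_1$. The mean flow is forced by $\mathbf n\cdot N=i\chi Fe^{i\mathbf q\cdot\mathbf x}$, where
$$
F=k_1^2\psi_1\psi_2''-k_2^2\psi_2\psi_1'' .
$$
It equals $\mathbf n\,v(z)e^{i\mathbf q\cdot\mathbf x}$ with $v=i\chi(\sigma Q)^{-1}(\partial_z^2-Q)^{-1}F$. After one integration by parts, its contribution to $E$ is

$$
\frac{\chi^2}{\sigma^2Q}\int_0^1H\,(\partial_z^2-Q)^{-1}F\,dz,\tag{5}
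$$

where
$$
H=\sigma\Theta_1\Theta_2+k_1^2k_2^2\psi_1\psi_2+k_2^2\psi_1''\psi_2-(Q-k_1^2-k_2^2)\psi_1'\psi_2'
$$
and $\chi^2=k_1^2k_2^2-\frac14(Q-k_1^2-k_2^2)^2$. This too is meromorphic. Continuity excludes poles at real $\varphi$.

At $Q=-n^2\pi^2$, with $n$ odd, the residue of Eq. (5) is a nonzero multiple of $F_nH_n$, where $f_n=\int_0^1f\sin n\pi z\,dz$. A smooth even $f$ that vanishes at the plates has $f_n=-2f''(0)/(n\pi)^3+O(n^{-5})$. With $\Omega=\psi_1''(0)\psi_2''(0)\ne0$, this gives
$$
\frac{F_n}{k_1^2-k_2^2}=-\frac{2\Omega}{(n\pi)^3}+O(n^{-5}),\qquad H_n=-\frac{4\Omega}{n\pi}+O(n^{-3}),
$$
uniformly as $\delta\to0$. When $Q_-=-n^2\pi^2$ we have $Q_+>0$, where $E$ is regular. For large $n$, both $K_{+-}$ and $K_{-+}$ thus have a simple pole at this angle.

Their residues are of exact order $\delta$, and have opposite signs. Hence $D$ has a pole at a point where $K_0$ is regular. If $K_0D''-DK_0''$ vanished identically, the odd function $K_0D'-DK_0'$ would be constant, and so zero. Then $D$ would be a multiple of $K_0$, which is impossible. ∎

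We now choose the modes. We work with fields that are mirror symmetric in $x$ and in $y$. Mode $j$ has planform $\cos\kappa_jx\cos\beta_jy$, where $(\kappa_j,\beta_j)=k_{s_j}(\cos\varphi_j,\sin\varphi_j)$. Each of its four wavevectors carries the real amplitude $a_j/\sqrt2$. If $\varphi_j=0$ there are two wavevectors, and each carries $a_j$. The intensity is $I_j=a_j^2$.

Three modes are resonant. Modes $B$ and $C$ have wavevectors $(k_+,0)$ and $(k_-,0)$. Mode $A$ lies on the outer circle with $2\kappa_A=k_++k_-$, so that

$$
(k_+,0)+(k_-,0)=(\kappa_A,\beta_A)+(\kappa_A,-\beta_A).\tag{6}
$$

The others form three *clusters* of $m_0$, $m_1$ and $m_2$ modes with nearly equal angles:

- cluster 0 lies on the outer circle at angle $\varphi_A+d$;
- cluster 1 lies on the outer circle at angle $\varphi_1$;
- cluster 2 lies on the inner circle at angle $\varphi_2$.

If there are no further resonances, Eq. (4) becomes

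$$
\dot a_j=a_j(\lambda_j-f_j),\qquad f_j=\sum_i\mathcal K_{ji}I_i-\gamma_jI_j+f_j^{\rm res}.\tag{7}
$$

Here $\mathcal K_{ji}=\frac12[K_{s_js_i}(\varphi_j-\varphi_i)+K_{s_js_i}(\varphi_j+\varphi_i)]$. Also $\gamma_j=g_{s_j}/2$, except that $\gamma_B=g_+$ and $\gamma_C=g_-$. The only resonant terms are
$$
f_A^{\rm res}=T_Aa_Ba_C,\qquad f_B^{\rm res}=T_BI_Aa_C/a_B,\qquad f_C^{\rm res}=T_CI_Aa_B/a_C .
$$
At onset the four wavevectors in Eq. (6) coalesce, and their interaction coefficient tends to $2g_0$. Hence

$$
\varphi_A\to0,\qquad T_A\to2g_0,\qquad T_B,T_C\to g_0,\qquad\mathcal K_{ij}\to2g_0\quad(i,j=A,B,C).\tag{8}
$$

In the next two lemmas we treat Eq. (7) as an abstract system, with free $\lambda_j$ and with exactly equal angles in each cluster. The map $I\mapsto f$ then splits into two parts. One is an invertible linear map of the deviations from the cluster means. The other is a *reduced map* of six variables: $I_A$, $I_B$, $I_C$ and the three cluster totals. It has the form of Eq. (7), with $\gamma_a$ replaced by $\rho_a=\gamma_a/m_a$ for cluster $a$.

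A *fold* is a point where the Jacobian $\partial f$ has a one-dimensional kernel, with right and left null vectors $r$ and $l$ such that $l\cdot\partial^2f(r,r)\ne0$. Folds persist under small changes of the map.

**Lemma 2.** *For all $R\in(R_c,R_*)$ outside a discrete set, one can choose $\varphi_1,\varphi_2\in(0,\pi/2)$, $d$ and $m_0\ge6$ so that the reduced map with $\rho_1=\rho_2=0$ has a fold, at positive intensities, with $(l_1r_1)(l_2r_2)<0$.*

*Proof.* We shall require finitely many meromorphic functions of $R$ to be nonzero. Each will be checked near onset, so only a discrete set of $R$ is excluded.

*(i) The signs.* Let $G$ be the matrix of the nonresonant part of the reduced map, and let $P=\{B,0,1,2\}$. We first study the vectors defined by

$$
r_A=l_A=1,\qquad r_C=l_C=0,\qquad G_{PP}r_P=-G_{PA},\qquad l_P^TG_{PP}=-G_{AP}.\tag{9}
$$

At $d=\rho_0=0$ these are solved by $r_0=l_0=-1$, with the other components in $P$ zero. We expand to first order in $(\rho_0,d)$ and eliminate the indices $B$ and $0$. Their block is the symmetric matrix
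$$
J=\begin{pmatrix}g_+&\mathcal K_{BA}\\ \mathcal K_{AB}&\mathcal K_{AA}\end{pmatrix},
$$
whose determinant tends to $-2g_0^2$ at onset. Let $\Sigma$ be the remaining $2\times2$ Schur complement. The first-order equations are

$$
\Sigma\binom{r_1}{r_2}=\binom{u_1}{u_2},\qquad\Sigma^T\binom{l_1}{l_2}=\binom{u_1}{\tilde u_2}.\tag{10}
$$

The right sides are linear forms in $(\rho_0,d)$. They are $u_1=\ell[K_{++}](\varphi_1)$, $u_2=\ell[K_{-+}](\varphi_2)$ and $\tilde u_2=\ell[K_{+-}](\varphi_2)$, where
$$
\ell[K](\varphi)=\tfrac d2[K'(\varphi+\varphi_A)-K'(\varphi-\varphi_A)]-z_BK(\varphi)-\tfrac{z_0}2[K(\varphi+\varphi_A)+K(\varphi-\varphi_A)],
$$
$$
J\binom{z_B}{z_0}=\binom{d\,K_{++}'(\varphi_A)}{\frac d2K_{++}'(2\varphi_A)-\rho_0}.
$$

The form $u_1$ is not identically zero, since it equals $\rho_0$ at $\varphi_1=\varphi_A$. At onset, with $\tilde d=\varphi_Ad$ held fixed, Eq. (8) gives
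$$
\ell[K]\to\tilde d\,K''+\frac{\rho_0-\tilde dK_0''(0)}{2g_0}\,K .
$$
The determinant of the pair $(u_2,\tilde u_2)$ in the variables $(\rho_0,\tilde d)$ is therefore $\delta(K_0D''-DK_0'')/2g_0+o(\delta)$. By Lemma 1, $u_2$ and $\tilde u_2$ are independent for generic $\varphi_2$, except at a discrete set of $R$.

Now let $(\varphi_1,\varphi_2)$ be complex. Approach a generic point of the line on which $\varphi_1-\varphi_2$ equals the common pole of Lemma 1. Then $\Sigma_{12}$ and $\Sigma_{21}$ diverge, while the other coefficients in Eq. (10) stay finite. So $\Sigma$ is invertible nearby, and the directions of the forms $r_1,l_1,r_2,l_2$ tend to those of $u_2,\tilde u_2,u_1,u_1$.

It follows that all four forms are nonzero, and that one of $r_1,l_1$ is parallel to none of the other three. These are nonvanishing conditions on meromorphic functions, so they also hold for generic real angles. The quartic $l_1r_1l_2r_2$ then has a simple linear factor, and is negative on an open cone in the half plane $\rho_0>0$. This cone contains rays with arbitrarily small points $(\gamma_0/m_0,d)$. At such points the vectors in Eq. (9) have the required signs.

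*(ii) The fold.* The cluster equations are linear. Eliminating them leaves $f_i=\sum_j M_{ij}I_j+f_i^{\rm res}$ for $i,j\in\{A,B,C\}$, up to constants. At $d=\rho_0=0$, row and column $A$ of $M$ vanish, except for $M_{AA}=-\gamma_A$. At that point we require $M_{BB}\neq0$ and $\det\tilde M\ne0$, where
$$
\tilde M=\begin{pmatrix}M_{BB}&M_{BC}+T_AT_B/\gamma_A\\ M_{CB}+T_AT_C/\gamma_A&M_{CC}\end{pmatrix}.
$$

To check this, eliminate cluster 0 first and approach the pole as before. The block of clusters 1 and 2 is then invertible, and its inverse tends to zero. Thus
$$
M_{ij}\to\mathcal K_{ij}-\mathcal K_{iA}\mathcal K_{Aj}/\mathcal K_{AA}-\gamma_i\delta_{ij}.
$$
By Eq. (8), the resulting $\tilde M$ tends at onset to $g_0\left(\begin{smallmatrix}-1&4\\4&-1\end{smallmatrix}\right)$. Outside a discrete set of $R$, both requirements therefore hold for generic real angles, and $T_AT_C\neq0$. We fix such angles, and then a small $(\rho_0,d)$ from step (i).

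Put $c=a_C$. Fix $f_A$ and $f_B$ at the values that they take at $(I_A,a_B,c)=(\alpha,1,0)$, and solve for $I_A$ and $a_B$ as analytic functions of small $(c,\alpha)$. The remaining component is
$$
f_C=T_C\alpha/c+\mathcal H(c,\alpha),
$$
with $\mathcal H$ analytic. A nondegenerate critical point of this function of $c$ is a fold.

At $d=\rho_0=\alpha=0$ one finds $I_A=T_Aa_Bc/\gamma_A$ and $\mathcal H=\text{const}+c^2\det\tilde M/M_{BB}$. For our small $(\rho_0,d)$, therefore, $I_A(c,0)=\iota c+O(c^2)$ with $\iota\ne0$. Likewise $\mathcal H(c,0)=\text{const}+\mathcal H_jc^j+\dots$, with $\mathcal H_j\ne0$ and $j=1$ or $2$.

The critical points satisfy $T_C\alpha=c^2\partial_c\mathcal H$, which has a solution $\alpha=O(c^{j+1})$. On it,
$$
\partial_c^2f_C=j(j+1)\mathcal H_jc^{j-2}[1+O(c)]\ne0 .
$$
Every small $c$ with $\iota c>0$ thus gives a fold with $I_A>0$. The cluster intensities are arbitrary, since $\partial f$ does not depend on them.

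As $c\to0$, the right null vector has $r_C/r_A=O(c)$ and $r_B/r_A\to-M_{BA}/M_{BB}$. For the left null vector, column $A$ of the Jacobian gives $l_C=O(c)(|l_A|+|l_B|)$. Column $B$ then gives $l_B/l_A\to-M_{AB}/M_{BB}$. These limits are exactly Eq. (9), so the signs found in step (i) hold for small $c$. ∎

We take $c$ small enough for one further property. With the clusters frozen, the Jacobian of the equations for $(I_A,a_B,a_C)$ at the fold becomes triangular as $c\to0$, with diagonal $0,\,-2g_+,\,T_C\iota$. For small $c$ it therefore has no nonzero imaginary eigenvalue.

**Lemma 3.** *For large $m_1=m_2=m$ and suitable $\lambda_j$, Eq. (7) has a horseshoe that persists under $C^1$-small perturbations.*

*Proof.* The fold persists for large $m$. Any distribution of intensity within the clusters becomes an equilibrium if we set $\lambda=f(I)$. With $\tau_j=1/(2I_j)$, its eigenvalues $s$ solve $\det(\partial f+s\,\mathrm{diag}\,\tau)=0$.

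Eliminating the individual cluster members removes a factor whose zeros are real and positive. It leaves a $6\times6$ determinant $\mathcal P(s)$. In it $s\tau_j$ is added to the diagonal for $j=A,B,C$, and $\rho_a$ is replaced by

$$
\rho_a(s)=\Big[\sum_{j\in a}(\gamma_a-s\tau_j)^{-1}\Big]^{-1}=\rho_a-t_as-v_as^2+O(s^3).\tag{11}
$$

Here $m_at_a$ is the mean of the $\tau_j$ in cluster $a$, and $m_a\gamma_av_a$ is their variance. We fix distinct $\tau_j$ in cluster 0. Then $\mathcal P=\mathcal P_1s+\mathcal P_2s^2+\mathcal P_3s^3+\dots$, with
$$
\mathcal P_1=c_1t_1+c_2t_2+\text{const},\qquad\mathcal P_2=c_1v_1+c_2v_2+(\text{a polynomial in }t_1,t_2).
$$

The cofactors $c_a$ equal $l_ar_a$ up to a common nonzero factor, so they have opposite signs. We can therefore solve $\mathcal P_1=\mathcal P_2=0$ with $t_a>0$ and $v_a>2t_a^2/\gamma_a$, and with values that have positive limits as $m\to\infty$.

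For large $m$ these moments are realized by distinct positive $\tau_j$. Give one member of each of the two clusters an arbitrarily small $\tau_j$, which contributes about $t_a^2/\gamma_a$ to $v_a$. Space the others evenly. Their spread is $O(\sqrt m)$ and their mean is of order $m$, so they are positive.

Next we perturb the $\tau_j$ in all three clusters, keeping the means and variances fixed. Since $\mathcal P_3$ depends on the third moment of cluster 1, generically $\mathcal P_3\ne0$.

Generically there is also no root $s=i\omega\ne0$. The vectors $1$, $\tau_j$ and $(\gamma_a\pm i\omega\tau_j)^{-2}$, indexed by $j\in a$, are independent, since a relation would give a polynomial of degree at most five with at least six roots. So the map from the allowed $\tau$ to $(\rho_a(i\omega))_{a=0,1,2}\in\mathbb C^3$ is a submersion. As a polynomial in these three numbers $\mathcal P(i\omega)$ is nonzero, because its leading coefficient is the characteristic determinant with the clusters frozen. For each $\omega$, the condition $\mathcal P(i\omega)=0$ thus has real codimension at least two. The union over $\omega$ is semialgebraic, of codimension at least one.

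We now have a triple zero eigenvalue with a single eigenvector, and no other spectrum on the imaginary axis. By varying $t_1$ and $v_1$ we move the three eigenvalues to $0,\pm i\zeta$. We also replace $\lambda$ by $\lambda+\nu l$. In suitable coordinates, the flow on the center manifold is
$$
\dot y_1=y_2+O(|\nu|+|y|^2),\qquad\dot y_2=y_3+O(|\nu|+|y|^2),\qquad\dot y_3=-\zeta^2y_2+b_0\nu+b_1y_1^2+\dots
$$
The dots denote the other terms of order two or higher in $(y,\nu)$. At $\zeta=0$ we have $b_0\propto l\cdot l\ne0$ and $b_1\propto l\cdot\partial^2f(r,r)\ne0$. Scale $y_n$ by $\zeta^{n+2}$, $\nu$ by $\zeta^6$, and time by $1/\zeta$. After a constant rescaling, the flow converges in $C^1$ on bounded sets, as $\zeta\to0$, to the Michelson system

$$
y'''+y'+\tfrac12y^2=C^2,\tag{12}
$$

with $C$ arbitrary.

Wilczak [13] proved that for certain $C>0$, Eq. (12) has orbits homoclinic to its saddle foci $y=\pm\sqrt2C$. Their eigenvalues sum to zero, so the real eigenvalue is twice as large in modulus as the real part of the complex pair. Shilnikov's theorem [16] then gives a hyperbolic horseshoe. This survives for small $\zeta$. Since the center manifold is normally hyperbolic, it also survives $C^1$-small perturbations of Eq. (7). ∎

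It remains to find Eq. (7) inside Eq. (1). All the $\lambda_j$ must be adjusted, although only the two side lengths are available. We now exclude the countably many $R$ for which the strictly decreasing function $X=k_-/k_+$ is algebraic.

**Lemma 4.** *After an arbitrarily small change of the angles of the cluster modes, there is a sequence of wavevector lattices $\Delta\mathbb Z\times\Delta'\mathbb Z$ and numbers $h>0$, with $\Delta\to0$ and $\eta\equiv h^2/\Delta\to0$, such that:*

1. *the lattices contain modes converging to the chosen ones, with growth rates $h^2[\lambda_j+o(1)]$;*
2. *four of their wavevectors sum to zero only in opposite pairs or through Eq. (6);*
3. *every other eigenvalue of $\mathcal L$ on mirror-symmetric fields has modulus at least $\mathrm{const}\cdot\Delta$.*

*Proof.* Take a large integer $n_A$, and consider the rows $k_y=n\beta_A/n_A$ with $n\ge0$. Their intersections with the neutral circles become dense as $n_A$ grows. Move each cluster mode to a nearby intersection, using distinct rows other than $0$ and $n_A$.

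In units of $k_+$, and with $p=n/n_A$, the intersections with the outer and inner circles have
$$
\kappa^2=1-p^2+\tfrac14p^2(1+X)^2\qquad\text{and}\qquad\kappa^2=X^2-p^2+\tfrac14p^2(1+X)^2 .
$$
None vanishes, because $X$ is transcendental. Except for $A$, $B$ and $C$, these are distinct squarefree quadratics in $\mathbb Q[X]$. No two are proportional, since all equal 1 at $X=1$. By Kummer theory their square roots, together with 1, are linearly independent over $\mathbb Q(X)$. The only rational relation among all the intersections $\kappa>0$ is therefore $\kappa_B+\kappa_C=2\kappa_A$. Together with the choice of distinct rows, this gives property 2.

By Kronecker's theorem, the numbers $\kappa/\Delta$, with $\kappa_C$ omitted, approach any prescribed values modulo 1 for arbitrarily small $\Delta$. Given $\eta$ and real numbers $e_j$, we can thus arrange two things:

- each chosen mode has a lattice wavenumber $\kappa_j+\eta\Delta[e_j+o(1)]$, where $e_C=2e_A-e_B$ and Eq. (6) remains exact;
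- every other intersection lies nearly midway between lattice points.

We set $\Delta'=(1+h^2e_0)\beta_A/n_A$. The squared wavenumber of mode $j$ is then displaced by $2h^2[\kappa_je_j+\beta_j^2e_0+o(1)]$. Since $\lambda'(k_\pm)\ne0$, we obtain property 1 by choosing first $e_B$ and $e_C$, then $e_0$ for mode $A$, and then the remaining $e_j$. All other lattice points are at least $\mathrm{const}\cdot\Delta$ from the circles, which gives property 3. ∎

*Proof of Theorem 1.* We need a center manifold reduction that is uniform along this sequence. Let $\|\cdot\|_0$ and $\|\cdot\|_1$ be the sums, over horizontal wavevectors, of the $L^2$ norms and of the norms $\mathcal D^{1/2}$ of the Fourier components. Since $H^1(0,1)\subset L^\infty$,
$$
\|N(U_1,U_2)\|_0\le\text{const}\,\|U_1\|_1\|U_2\|_1 .
$$
Consider a spectral subspace on which the spectrum of $\mathcal L$ avoids $(-\omega,\omega)$, with $\omega\le1$. The two-sided Green's function of $\partial_t-\mathcal L$ on it, as a map from $\|\cdot\|_0$ to $\|\cdot\|_1$, is bounded by $\text{const}\,(1+|t|^{-1/2})e^{-\omega|t|/2}$. This follows from Eq. (2) and the spectral theorem at each wavevector. Neither constant depends on the lattice.

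Let $V_0(a)$ be the sum of the chosen modes with amplitudes $a_j$, and write
$$
U=h\,[V_0+\eta^{1/2}Y]+h^2\,[\tfrac12\mathcal L^{-1}N(V_0,V_0)+Z].
$$
Here $Y$ is even and orthogonal to the chosen modes, and $Z$ is odd. By the parity rules, Eq. (1) becomes

$$
\begin{aligned}
\dot a&=h^2[\mathcal F(a)+O(\|Y\|_1+\|Z\|_1)],\\
\dot Y&=\mathcal LY+O(\Delta\eta^{1/2}),\\
\dot Z&=\mathcal LZ+O(\eta^{1/2}).
\end{aligned}\tag{13}
$$

The remainders are polynomial maps, and those for $Y$ and $Z$ obey the stated bounds in $\|\cdot\|_0$, together with their derivatives, on bounded sets. By Lemma 4, the cubic $\mathcal F$ converges to the vector field of Eq. (7), with the slightly changed angles.

The Green's operators for $Y$ and $Z$ have norms $O(1/\Delta)$ and $O(1)$. The integral equations for both therefore have right sides of size $O(\eta^{1/2})$. This remains true with a time weight $e^{-bh^2|t|}$ for any fixed $b$, because $h^2\ll\Delta$.

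Cut off the equations outside a ball in $a$ that contains the horseshoe, and restrict $(Y,Z)$ to the unit ball. The integral equation for $a$ has Lipschitz constant $O(1/b)$. For large $b$ and small $\eta$, the Lyapunov–Perron construction [17] thus gives an invariant graph $(Y,Z)(a)$ with $C^1$ norm $O(\eta^{1/2})$. In the time $h^2t$, the flow on this graph is as close as we wish to Eq. (7) in $C^1$. By Lemma 3 it contains a horseshoe. Its orbits are solutions of Eq. (1) that are bounded in $H^1$ for all time, and hence smooth.

The conditions used are open in $(\Delta,\Delta')$. So the horseshoe exists, with uniformly bounded return times, for all spacings in some open rectangle. If the sides $L_x$ and $L_y$ are large enough, that rectangle contains a point $(2\pi n_x/L_x,\,2\pi n_y/L_y)$ with integers $n_x,n_y$. The corresponding solutions are periodic in the cell. By mirror symmetry they also satisfy the stress-free, insulating sidewall conditions. ∎

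We turn to the correlation length. Let $\vartheta_{\mathbf k}$ be a Fourier coefficient of the depth-averaged temperature, which models the shadowgraph signal. (A cell with sidewalls is first extended by reflection.) For $\mathbf k\ne0$ let $S(\mathbf k)=\int_0^{t_0}|\vartheta_{\mathbf k}|^2dt$. With averages weighted by $S$, we define as in Ref. [2]

$$
\xi=[\langle k^2\rangle-\langle k\rangle^2]^{-1/2}.\tag{14}
$$

The measurements are consistent with $\xi\propto\epsilon^{-1/2}$ [18]. Li, Xi and Gunton [19] predicted an exponent of at least $1/2$ from a model equation, using a random phase approximation and a scaling hypothesis. The following statement needs none of these assumptions.

**Theorem 2.** *There are constants $c_*,\epsilon_1>0$, independent of $\sigma$ and of the cell, with the following property. If $0<\epsilon<\epsilon_1$, every solution that obeys the energy inequality and has $\int_0^\infty\mathcal D\,dt=\infty$ satisfies $\xi\ge c_*\epsilon^{-1/2}$ for all large $t_0$. The horseshoes of Theorem 1 can be chosen with $\xi$ arbitrarily close to $2/(k_+-k_-)\sim\mathrm{const}\cdot\epsilon^{-1/2}$.*

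*Proof.* Let $\mathcal E=\mathcal D-2\sqrt{R_c}\,\overline{w\theta}$. The energy inequality bounds the time integral of Eq. (2) by the initial energy. Hence $\int\mathcal E\le\text{const}+\frac\epsilon2\int\mathcal D\le\epsilon\int\mathcal D$ for large $t_0$.

Away from $k_c$, the linear theory gives $\mathcal E_{\mathbf k}\ge\text{const}\,\mathcal D_{\mathbf k}$. Near $k_c$, write the Fourier component as $A\Psi_{\mathbf k}+U^\perp$, using the eigenfunction for $R=R_c$ and $\sigma=1$. Then
$$
\mathcal E_{\mathbf k}\ge\text{const}\,[(k-k_c)^2|A|^2+\mathcal D(U^\perp)].
$$
Since $\int\Theta\,dz\ne0$, both cases give
$$
(k-k_c)^2|\vartheta_{\mathbf k}|^2\le C_1\mathcal E_{\mathbf k},\qquad\mathcal D_{\mathbf k}\le C_1(|\vartheta_{\mathbf k}|^2+\mathcal E_{\mathbf k}),
$$
while $\mathcal D_0=\mathcal E_0$. For $\epsilon<1/(2C_1)$, the second inequality gives $\int\mathcal D\le2C_1\sum S$. The first then gives
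$$
\xi^{-2}+(\langle k\rangle-k_c)^2=\langle(k-k_c)^2\rangle\le2C_1^2\,\epsilon .
$$

In Lemma 3, one mode on each neutral circle was given an arbitrarily small $\tau_j$, and so an arbitrarily large intensity. We choose these two modes to dominate $S$ with equal weights. Their relative fluctuations vanish as $\zeta\to0$. The other terms in $U$ are $o(h)$ in $\|\cdot\|_1$, which controls the second moment. So $\xi^{-1}$ approaches $(k_+-k_-)/2$. ∎

The range of Theorem 1 includes the values of $\epsilon$ at which spiral defect chaos was found [2], where straight rolls are stable. It also includes arbitrarily small $\epsilon$, where the leading-order amplitude equations are variational. Chaotic solutions thus require neither sidewalls, nor non-Boussinesq effects, nor a small Prandtl number. A wide layer is enough, and the smallest correlation length of such solutions diverges with exponent exactly $1/2$.

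These solutions are not the spiral state itself. They are unstable and of small amplitude, and their wavenumbers lie near the neutral curve. The proof gives no numerical value for $\Gamma_0$, and it does not cover no-slip sidewalls. It remains to be proved that Eq. (1) has a chaotic *attractor* in this range, with an entropy proportional to the area of the cell.
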